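\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}\newcommand{\Pro}{\mathbb P^1}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ia}{\mathfrak a}\newcommand{\ib}{\mathfrak b}
\newcommand{\ddc}{\mathrm{dd^c}}\newcommand{\dc}{\mathrm{d^c}}\newcommand{\dd}{\mathrm d}
\newcommand{\NA}{\mathrm{NA}}\newcommand{\us}{\underline s}
\newcommand{\fE}{\mathrm E}\newcommand{\fH}{\mathrm H}\newcommand{\fJ}{\mathrm J}
\newcommand{\fM}{\mathrm M}\newcommand{\fR}{\mathrm R}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Scal}{Scal}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Fut}{Fut}

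\newtheorem{defi}{Definition}[subsection]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{remark}[defi]{Remark}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{subsection}

\begin{document}
\title[Log canonical test configurations and the cscK problem]{Log canonical test configurations and the cscK problem on K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the uniform Yau--Tian--Donaldson conjecture for all compact K\"ahler manifolds, with no restriction on the class or on the automorphisms, for cscK, extremal and weighted extremal metrics. On K\"ahler spaces with klt singularities, we show that uniform K-stability is equivalent to the coercivity of the Mabuchi functional. For every K\"ahler class on a manifold and every $1<q\le\infty$, we compute from test configurations the infimum of the $L^q$ distance between the scalar curvature and its average.
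\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The conjecture}
Let $\alpha$ be a K\"ahler class on a compact K\"ahler manifold $X$. The Yau--Tian--Donaldson (YTD) conjecture predicts that degenerations of $(X,\alpha)$ decide whether $\alpha$ contains a K\"ahler metric of constant scalar curvature (a cscK metric).

The degenerations in question are the K\"ahler test configurations of \cite{DR17,SD18}. Each carries a norm $\fJ^\NA$ and a Mabuchi invariant $\fM^\NA$, which is a variant of the Donaldson--Futaki invariant $\DF$. If a compact torus $T$ acts, one keeps only the equivariant test configurations and, following \cite{His16a}, replaces the norm by its infimum $\fJ_T^\NA$ over twists by $T$. The pair $(X,\alpha)$ is \emph{$T$-uniformly K-stable} if $\fM^\NA\ge\delta\,\fJ^\NA_T$ for some $\delta>0$.

\begin{conjecture}[Uniform YTD conjecture]
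Let $T$ be a maximal compact torus in the reduced automorphism group of $X$. Then $\alpha$ contains a cscK metric if and only if $(X,\alpha)$ is $T$-uniformly K-stable.
\end{conjecture}

Liu has recently announced a counterexample to the version without uniformity \cite{Liu26}.

\subsection*{A variational approach}
By \cite{CC21a,CC21b,BDL20}, existence amounts to the coercivity, modulo automorphisms, of the Mabuchi functional $\fM$. If coercivity fails, there is a geodesic ray along which $\fM$ has non-positive slope. The task is to turn that ray into a test configuration. This plan goes back to Berman--Boucksom--Jonsson \cite{BBJ21} and Chi Li \cite{Li22}.

For projective manifolds, after the work of Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang \cite{DZ25}, the plan was completed by Trusiani \cite{Tru26a}. For transcendental classes, Mesquita-Piccione \cite{MP24} obtained a unique cscK metric from uniform K-stability over the space of all non-Archimedean potentials of finite energy. With Witt Nystr\"om he weakened the hypothesis to K-stability for models \cite{MPWN25}. Trusiani then proved the conjecture when the reduced automorphism group is trivial \cite{Tru26b}. He lists automorphisms, weights and singularities as the next problems, and we treat all three.

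\subsection*{General strategy and main results}

\begin{theorema}\label{A}
The uniform YTD conjecture holds for every K\"ahler class on every compact K\"ahler manifold. It also holds for extremal metrics, and for weighted extremal metrics with arbitrary smooth positive weights, with the corresponding invariant $\fM^\NA$.
\end{theorema}

The next result settles the singular form of the conjecture, recorded as open in the introduction of \cite{MP24}. To our knowledge it is new even for projective varieties.

\begin{theorema}\label{B}
Let $(X,\omega)$ be a normal compact K\"ahler space with klt singularities, and let $T$ be a possibly trivial compact torus acting holomorphically with a moment map. The Mabuchi functional is coercive modulo $T_\C$ if and only if $(X,[\omega])$ is $T$-uniformly K-stable.
\end{theorema}

The third result measures how far an unstable class is from containing a cscK metric. Here $\us$ is the average scalar curvature, $L^q$ norms are taken for the normalized volume form of $\omega'$, and $\|(\cX,D)\|_p$ is the $L^p$ norm, modulo constants, of the Hamiltonian of the test configuration $(\cX,D)$.

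\begin{theorema}\label{C}
Let $\alpha$ be a K\"ahler class on a compact K\"ahler manifold, let $1<q\le\infty$, and let $1/p+1/q=1$. Then
\[
\inf_{\omega'\in\alpha}\|\Scal(\omega')-\us\|_{L^q}=\max\Big\{0,\ \sup_{\|(\cX,D)\|_p>0}\frac{-\DF(\cX,D)}{\|(\cX,D)\|_p}\Big\}.
\]
In particular, $(X,\alpha)$ is K-semistable if and only if $\alpha$ contains K\"ahler metrics whose scalar curvatures converge uniformly to $\us$.
\end{theorema}

All three theorems rest on the following approximation result. It holds in both the weighted smooth setting and the unweighted klt setting.

\begin{theorema}\label{D}
Let $(u_t)$ be a $T$-invariant psh geodesic ray of finite energy, starting at $0$, with $\lim_t\fM(u_t)/t<\infty$. For every $\varepsilon>0$ there is a $T$-equivariant K\"ahler test configuration $(\cX,D)$, with associated ray $(\psi_t)$, such that
\[
\fM^\NA(\cX,D)\le\lim_{t\to\infty}\frac{\fM(u_t)}t+\varepsilon,\qquad \liminf_{t\to\infty}\frac{d_1(u_t,\psi_t)}t\le\varepsilon .
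\]
\end{theorema}

The usual approximation of a ray by multiplier ideals gives no control on the log discrepancies of the resulting central fibers. We therefore pass to a log canonical model over $X\times\Pro$, which exists by finite generation. On each component of its central fiber, the log discrepancy \emph{equals} the difference between the old and new vanishing orders. The entropy then becomes a Monge--Amp\`ere integral, and monotonicity of the Monge--Amp\`ere operator bounds it by the entropy of the ray. A bootstrap with Bergman kernels shows that the model loses only a fixed amount of positivity.

\subsection*{Relation with earlier work}
In non-Archimedean language, our model represents an envelope of the form $\mathrm P(\varphi+\varepsilon A_X)$. Such envelopes appear in \cite{Xia23}. Darvas--Zhang use them to regularize the entropy by log discrepancy models \cite{DZ25,DZ26}, whose polarizations need not be nef. What we add is that a local version of the envelope is an honest K\"ahler test configuration. This takes the place of the special Fujita approximations of \cite{Tru26a,Tru26b}, and no non-Archimedean Monge--Amp\`ere equation is needed. Our use of Jensen's inequality comes from \cite{Li22}, and the bootstrap is in the spirit of the iterations of Siu and Tsuji for pluricanonical forms.

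The inequality $\ge$ in Theorem~\ref{C} goes back to Donaldson \cite{Don05}, and to Dervan \cite{Der18} for K\"ahler classes. Donaldson conjectured equality for $q=2$ on polarized manifolds. Xia proved a metric analogue \cite{Xia21}, and Hisamoto recently proved the conjecture by means of a proximal equation and the Leray--Schauder degree \cite{His26}. Our argument is of the same kind, and covers all classes and all $q>1$.

We do not prove that coercivity yields a singular cscK metric on every klt space. Where this is known \cite{PTT23,BJT24,PT24}, Theorem~\ref{B} gives existence from K-stability. We also leave open the exponent $q=1$ in Theorem~\ref{C}.

\subsection*{Organization of the paper}
\begin{itemize}
\item Sections~\ref{s1} and~\ref{s2} collect energy estimates and slope formulas.
\item Section~\ref{s3} constructs the log canonical test configurations.
\item Section~\ref{s4} proves Theorem~\ref{D}.
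\item Section~\ref{s5} proves Theorems~\ref{A} and~\ref{B}.
\item Section~\ref{s6} proves Theorem~\ref{C}.
\end{itemize}

\section*{Notations and Conventions}
We normalize $\ddc=\frac i{2\pi}\partial\bar\partial$. Throughout, $X$ is a connected normal compact complex space of dimension $n$ with klt singularities; in particular $K_X$ is $\Q$-Cartier. We fix a K\"ahler form $\omega$, with class $\alpha$ and volume $V=\alpha^n$. A compact torus $T$ with Lie algebra $\mathfrak t$ acts effectively and holomorphically, preserving $\omega$, with a moment map $m_\omega$. Our sign convention is $\iota_\xi\omega=-\dd\langle m_\omega,\xi\rangle$.

Let $\mu$ be the probability measure defined by a smooth invariant metric on $K_X$, and put $\rho=-\ddc\log\mu$. If $X$ is smooth we take $\mu=\omega^n/V$. We set $\us=n[\rho]\cdot\alpha^{n-1}/V$.

We write $W=X\times\Pro$, with affine coordinate $\tau$ on $\Pro$, and $t=-\log|\tau|^2$. Pullbacks are omitted from the notation. For a function $f$ on $X\times\D^*$, we write $f_t=f(\cdot,e^{-t/2})$. On $W$, \emph{invariant} means $S^1\times T$-invariant.

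\section{Functionals on finite energy potentials}\label{s1}

\subsection{The Mabuchi functional}
Let $\cH$ be the space of smooth $T$-invariant $u$ such that $\omega_u=\omega+\ddc u$ is K\"ahler. Let $\cE^1$ be the space of $T$-invariant $\omega$-psh functions of finite energy. We write $\MA(u)=\omega_u^n/V$, $\fE$ for the Monge--Amp\`ere energy, and $\fJ(u)=\int u\MA(0)-\fE(u)$. For $u\in\cH$, the form $\omega_u$ has the moment map $m_u$ given by $\langle m_u,\xi\rangle=\langle m_\omega,\xi\rangle+\dc u(\xi)$.

We treat two settings at once:
\begin{itemize}
\item[(S)] $X$ is smooth, and $v>0$ and $w$ are smooth functions on the polytope $m_\omega(X)$;
\item[(K)] $X$ is klt, $v=1$ and $w=\us$.
\end{itemize}
Put $\MA_v(u)=v(m_u)\MA(u)$, with $v$ scaled so that this is a probability measure. Let $\fH(u)\ge0$ be its entropy relative to $\mu$. Let $\fR$ be the functional with $\fR(0)=0$ whose differential at $u$ is the signed measure
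\begin{equation}\label{dR}
V^{-1}\big(w(m_u)\,\omega_u^n-n\,v(m_u)\,\rho\wedge\omega_u^{n-1}-\langle\dd v(m_u),m_\rho\rangle\,\omega_u^n\big),
\end{equation}
where $m_\rho$ is the canonical moment map of $\rho$. We assume that \eqref{dR} has total mass zero. The \emph{Mabuchi functional} $\fM=\fH+\fR$ is then translation invariant. In setting (S), its critical points are Lahdili's $(v,w)$-cscK metrics \cite{Lah19}.

The operator $\MA_v$ and the functional $\fR$ extend continuously to $\cE^1$, and $\MA_v$ is comparable to $\MA$. We use the following known facts. For (S), see \cite{Dar15,BB17,BDL17} and \cite[\S6]{AJL23}. For (K), see \cite{BBEGZ19,Dar17,DG18} and, for convexity, \cite{DL22} and \cite[\S4]{PTT23}.
\begin{itemize}
\item[(P1)] The metric $d_1$ on $\cE^1$ is complete and comparable to $\int|u-u'|(\MA(u)+\MA(u'))$. Any two points are joined by a psh geodesic, and $d_1$-limits of psh geodesics are psh geodesics. Elements of $\cE^1$ have zero Lelong numbers on any resolution of $X$.
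\item[(P2)] $\fM$ is lower semicontinuous, and convex along psh geodesics. A $d_1$-bounded set on which $\fH$ is bounded is relatively compact.
\item[(P3)] For $g\in T_\C$, let $g\cdot u$ be the potential of $g^*\omega_u$ with $\fE(g\cdot u)=\fE(u)$. This is an isometric action, and $\fM(g\cdot u)=\fM(u)+\Fut(g)$ for a continuous character $\Fut\colon T_\C/T\to\R$.
\end{itemize}
We parametrize $T_\C/T$ by $\xi\mapsto e^\xi$, for $\xi\in\mathfrak t$. The curve $e^{t\xi}\cdot0$ is a psh geodesic. Put
\[
\fJ_T(u)=\inf_g\fJ(g\cdot u),\qquad |u|_T=\inf_{g\in T_\C,\,c\in\R}d_1(0,g\cdot u+c).
\]
The function $|\cdot|_T$ is $1$-Lipschitz, and $1+\fJ_T$ is comparable to $1+|\cdot|_T$. We call $\fM$ \emph{coercive modulo $T_\C$} if $\fM\ge\delta\fJ_T-C$ for some $\delta,C>0$.

Finally, Jensen's inequality gives
\begin{equation}\label{jensen}
\int f\MA_v(u)\le\fH(u)+\log\int e^f\dd\mu .
\end{equation}

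\subsection{Two lemmas}

\begin{lemma}\label{holder}
There are $C,\gamma>0$ such that, for all $r\ge1$ and all $u,u',f\in\cE^1$ within distance $r$ of $0$,
\begin{gather}
\int(u'-u)\MA_v(u')\le\int(u'-u)\MA_v(u),\label{mono}\\
\Big|\int f\,\big(\MA_v(u)-\MA_v(u')\big)\Big|+|\fR(u)-\fR(u')|\le C\,d_1(u,u')^\gamma r^{1-\gamma}.\label{hold}
\end{gather}
In particular, $|\fR(u)|\le C(1+d_1(0,u))$.
\end{lemma}
\begin{proof}
We start from the standard unweighted bounds
\[
\int|u-u'|\MA(f)\le C\,d_1(u,u')^\gamma r^{1-\gamma},\qquad\int\dd f\wedge\dc f\wedge\omega_u^{n-1}\le Cr .
\]
The first follows from (P1) and \cite[Lemma A.1]{BBJ21}, applied to $\max(u,u')-u$ and $\max(u,u')-u'$.

In setting (S) we may assume by density that all potentials are smooth. In setting (K) the following integration by parts is valid in $\cE^1$. With $u_s=(1-s)u+su'$,
\[
\int f\,\big(\MA_v(u)-\MA_v(u')\big)=\frac nV\int_0^1\!\!\int_X v(m_{u_s})\,\dd f\wedge\dc(u'-u)\wedge\omega_{u_s}^{n-1}\,\dd s .
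\]
The same identity holds with $u'-u$ in place of $f$. The right side is then non-negative, which gives \eqref{mono}, and it is at most $Cd_1(u,u')$ by (P1). Cauchy--Schwarz now bounds the first term of \eqref{hold} by $C(d_1(u,u')\,r)^{1/2}$. For the second term, the measure \eqref{dR} at $u_s$ is dominated by $C\MA(u_s/2)$. We integrate $u'-u$ against it and use the first bound above.
\end{proof}

\begin{lemma}\label{rays}
Let $(u^j_t)_{0\le t\le L_j}$ be psh geodesics from $0$, of $d_1$-speed at most $1$. Suppose that $L_j\to\infty$ and $\fM(u^j_{L_j})\le\kappa_jL_j$, with $\kappa_j\to\kappa$. Then a subsequence converges to a psh geodesic ray with $\fM(u_t)\le\fM(0)+\kappa t$.
\end{lemma}
\begin{proof}
Convexity gives $\fM(u^j_t)\le\fM(0)+\kappa_jt$. By Lemma~\ref{holder}, $\fH(u^j_t)$ is bounded when $t$ is bounded. We conclude by (P1), (P2) and the Arzel\`a--Ascoli theorem.
\end{proof}

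\section{Test configurations and slopes}\label{s2}

\subsection{Test configurations}
For a prime divisor $E$ over $W$, put $b_E=\ord_E\tau$, and let $A(E)$ be its log discrepancy with respect to the pair $(W,X\times\{0\})$. Since $X$ is klt, we have $A(E)\ge0$, and $A(E)>0$ if $b_E=0$.

\begin{defi}
A \emph{test configuration} $(\cX,D)$ consists of a normal projective $\C^*\times T_\C$-equivariant modification $\cX\to W$, which is an isomorphism over $\{\tau\ne0\}$, and a $\Q$-Cartier divisor $D$ supported on the central fiber $\cX_0$. We require the class $\mathcal A=\alpha+D$ to be K\"ahler relative to $\Pro$.
\end{defi}

Concretely, the last condition asks for an invariant function $\psi$ over $0<|\tau|\le1$ with two properties. First, $\psi+\log|f_D|^2$ is smooth on $\cX$ for local equations $f_D$ of $D$. Second, $\Omega=\omega+\ddc\psi$ extends across $\cX_0$ as a K\"ahler form. We call $(\psi_t)$ an \emph{associated ray}. It lies in $\cH$ and satisfies $|\psi_t|\le C(1+t)$.

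The action preserves $D$, so $h=\partial_t\psi$ and $m=m_{\psi_t}$ extend smoothly across $\cX_0$. Regarding $\cX_0=\sum b_EE$ as a cycle, we put $\fM^\NA=\fH^\NA+\fR^\NA$, where
\begin{align*}
\fH^\NA&=\frac1V\sum_{E\subset\cX_0}A(E)\int_Ev(m)\,\Omega^n,\\
\fR^\NA&=\frac1V\int_{\cX_0}h\,\big(w(m)\,\Omega^n-n\,v(m)\,\rho\wedge\Omega^{n-1}-\langle\dd v(m),m_\rho\rangle\,\Omega^n\big).
\end{align*}
These are integrals of equivariant cohomology classes, so they do not depend on $\psi$. For $v=1$ and $w=\us$ we recover the usual invariant \cite{BHJ17,DR17,SD18}:
\[
\fM^\NA=V^{-1}\Big(K^{\log}_{\cX/\Pro}\cdot\mathcal A^n+\frac{\us}{n+1}\mathcal A^{n+1}\Big).
\]
We also put
\[
\fJ^\NA(\xi)=\lim_{t\to\infty}\frac{\fJ(e^{t\xi}\cdot\psi_t)}t,\qquad \fJ^\NA_T=\inf_{\xi\in\mathfrak t}\fJ^\NA(\xi).
\]
We show below that this limit exists and is continuous in $\xi$. For $\xi=0$ it is the intersection number $V^{-1}(\mathcal A\cdot\alpha^n-\mathcal A^{n+1}/(n+1))$. For rational $\xi$ it is the same number for the twisted test configuration.

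\begin{defi}
The pair $(X,\alpha)$ is \emph{$T$-uniformly K-stable} (for the weights $v,w$) if there is $\delta>0$ such that $\fM^\NA\ge\delta\fJ^\NA_T$ on all test configurations.
\end{defi}

\subsection{Slope formulas}
By a \emph{log resolution} we mean a projective resolution $\pi\colon\cZ\to W$ such that the reduced union $\Gamma$ of $\cZ_0$ and the exceptional divisors has simple normal crossings. For $E\subset\cZ_0$, let $s_E$ be the canonical section of $\cO(E)$, with a metric such that $|s_E|\le1$. Put
\[
\Theta=-\sum_{E\subset\cZ_0}A(E)\log|s_E|^2 .
\]
The next statement is a version of the slope formulas of \cite{BHJ19,SD18,DR17,Lah19,His16a}. We include a proof because we need it in both settings.

\begin{prop}\label{slope}
Let $(\cX,D)$ be a test configuration and $\cZ$ a log resolution dominating $\cX$. As $t\to\infty$:
\begin{enumerate}[(i)]
\item if $f=-\sum_{E\subset\cZ_0}g_E\log|s_E|^2+O(1)$, then
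\[
\frac1t\int f_t\MA_v(\psi_t)\longrightarrow\frac1V\sum_{E\subset\cX_0}g_E\int_Ev(m)\,\Omega^n;
\]
\item $\int e^{\Theta_t}\dd\mu=O(t^n)$;
\item $\fH(\psi_t)/t\to\fH^\NA$ and $\fR(\psi_t)/t\to\fR^\NA$;
\item $\fJ_T(\psi_t)/t\to\fJ_T^\NA$.
\end{enumerate}
\end{prop}
\begin{proof}
The fibers $\cZ_\tau$ converge to $\cZ_0$ as currents. Hence $\frac{\dd}{\dd t}\fR(\psi_t)\to\fR^\NA$, and the measures $\MA_v(\psi_t)$ converge on $\cZ$ to $V^{-1}\sum b_E\,v(m)\Omega^n|_E$. This limit charges neither the intersections of components nor the components contracted on $\cX$.

We have $t=-\sum b_E\log|s_E|^2+O(1)$. Thus $-t^{-1}\log|s_E|^2$ is bounded. Away from the intersections, it tends locally uniformly to $1/b_E$ along $E$ and to $0$ along the other components. This proves (i).

Near a point of $\cZ_0$, choose coordinates adapted to $\Gamma$ with $\tau=z_0^{b_0}\cdots z_r^{b_r}$. By the definition of log discrepancies, the measure $e^\Theta\mu$ on $\cZ_\tau$ is comparable to
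\[
\prod_{i>r}|z_i|^{2a_i-2}\,\sigma,\qquad\sigma=\Big|\frac{\dd z_1}{z_1}\wedge\dots\wedge\frac{\dd z_r}{z_r}\wedge\dd z_{r+1}\wedge\dots\wedge\dd z_n\Big|^2,
\]
with all $a_i>0$. On this fiber $-t\le\log|z_i|^2\le0$ for $i\le r$, so the mass is $O(t^r)$. This proves (ii).

By \eqref{jensen}, (i) and (ii), we get $\liminf\fH(\psi_t)/t\ge\fH^\NA$. Conversely, $\Omega^n\le C\sigma$ on $\cZ_\tau$, so
\[
\log\frac{\MA_v(\psi_t)}{\mu}\le\Theta_t+C+C\sum_{i>r}\big|\log|z_i|\big| .
\]
In the chart, $\cZ_\tau$ is the product of a hypersurface of bounded volume in $(z_0,\dots,z_r)$ with a polydisc. The last sum therefore has bounded integral against $\Omega^n$. Together with (i), this proves (iii).

For (iv), put $j_t(\xi)=\fJ(e^{t\xi}\cdot\psi_t)/t$. The ray $e^{t\xi}\cdot\psi_t$ is psh with linear growth, so its integral against $\MA(0)$ is convex in $t$ and has a slope. Its energy $\fE(\psi_t)$ also has a slope. Thus $j_t$ converges pointwise. Since $m$ is bounded, the functions $j_t$ are uniformly Lipschitz. Finally, $\xi\mapsto\fJ(e^\xi\cdot0)$ is convex and vanishes only at $0$. As $|\psi_t|\le C(1+t)$, this gives $j_t(\xi)\ge|\xi|/C-C$ for $t\ge1$. So the infima are attained in a fixed compact set, on which the convergence is uniform.
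\end{proof}

\begin{remark}\label{DF}
The Donaldson--Futaki invariant is
\[
\DF=\fM^\NA+V^{-1}\sum_{E\subset\cX_0}(b_E-1)\int_Ev(m)\,\Omega^n\ \ge\ \fM^\NA .
\]
A normalized base change of degree $d$ replaces $\psi_t$ by $\psi_{dt}$, and multiplies $\fM^\NA$ and all the norms by $d$. If every $b_E$ divides $d$, it makes the central fiber reduced. Hence $\DF$ and $\fM^\NA$ can be interchanged in Theorems~\ref{A}, \ref{B} and~\ref{C}. If $X$ is smooth, one may also restrict to smooth $\cX$. Indeed, passing to an equivariant resolution and perturbing the class to a K\"ahler one changes these invariants arbitrarily little.
\end{remark}

\section{Log canonical test configurations}\label{s3}

\subsection{Positivity of multiplier ideals}
A \emph{flag ideal} is an invariant coherent ideal of $\cO_W$ that contains a power of $\tau$.

\begin{defi}
Let $\ia$ be a flag ideal and $c\in\Q_{>0}$. A \emph{$\lambda$-potential of $\ia^c$} is an invariant $\lambda\omega$-psh function $\Phi$, defined near $X\times\{0\}$, such that $\Phi-c\log|f|^2$ is smooth on the normalized blow-up of $\ia$ whenever $f$ locally generates the pullback of $\ia$. It is \emph{strict} if $\lambda\omega+\ddc\Phi$ extends there as a K\"ahler form.
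\end{defi}

The pullback of $\ia$ is relatively ample, so strict $\lambda$-potentials exist for large $\lambda$. If a $\lambda_0$-potential exists, convex combinations give a strict $\lambda$-potential $\Phi$ for every $\lambda>\lambda_0$. For rational $\lambda$, the function $\Phi/\lambda$ then defines a test configuration on the normalized blow-up. Rescaling $\tau$, which changes $\Phi$ by $O(1)$, we may assume that it is defined near $X\times\overline\D$.

Put $G=\min\{0,\log(\MA(0)/\mu)\}$, so that $G=0$ when $X$ is smooth. On a resolution, $\MA(0)/\mu$ is comparable to a quotient of powers of sums of squares of holomorphic functions, and $\mu$ has $L^{1+\varepsilon}$ density. Thus $e^{-\varepsilon_0G}\in L^1(\mu)$ for some $\varepsilon_0>0$, and \eqref{jensen} gives
\begin{equation}\label{Gbound}
\int|G|\MA_v(u)\le C(1+\fH(u)).
\end{equation}

For a quasi-psh function $\Phi$, let $\cJ(\Phi)$ be the ideal of germs $f$ such that $|f|^2e^{-\Phi}$ is integrable for $\mu\otimes|\dd\tau|^2$. It is coherent, by Nadel's theorem on a resolution and Grauert's theorem. The next result is Demailly's regularization \cite{Dem92} with a uniform loss of positivity; compare \cite{Pop08}.

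\begin{prop}\label{bergman}
There is a constant $C_0$, depending only on $(X,\omega)$, with the following property. Let $\Phi$ be an invariant $\lambda\omega$-psh function near $X\times\{0\}$ such that $\cJ(\Phi)$ is trivial on $\{\tau\ne0\}$. Then $\cJ(\Phi)$ is a flag ideal, and it has a $(\lambda+C_0)$-potential $\Phi^\sharp$ with $\Phi^\sharp\ge\Phi+G-O(1)$.
\end{prop}
\begin{proof}
The ideal contains a power of $\tau$ by the Nullstellensatz and compactness. After rescaling $\tau$, the function $\Phi$ is defined near $X\times\overline\D$.

Fix finitely many open sets $U_j''\Subset U_j'\Subset U_j$ such that the $U''_j$ cover $X$. We take $U_j$ Stein, and relatively compact in a Stein open set on which $\omega=\ddc\phi_j$, a multiple of $K_X$ is trivial, and there is an embedding $z$ into some $\C^N$. For $U\subset U_j$ open, let $B_{j,U}$ be the Bergman kernel of the norm
\[
\|f\|^2=\int_{U\times\D}|f|^2e^{-\Phi-\lambda\phi_j}\,\dd\mu\,|\dd\tau|^2 ,
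\]
and put $\Phi_j=\log B_{j,U_j}-\lambda\phi_j$. This function is $\lambda\omega$-psh.

We use the standard $L^2$ theorems \cite{Dem12} as follows. Given a smooth point $x\in U_j$, remove from $U_j$ the zero set of a holomorphic function that vanishes on the singular locus but not at $x$. This leaves a Stein manifold. On it, functions are top-degree forms with values in $-K_X$, and the chosen trivialization gives $-K_X$ a flat metric whose volume form is comparable to $\mu$. Holomorphic $L^2$ functions extend back to $U_j\times\D$, by normality.

\emph{Step 1: localization.} Let $U'\Subset U\subset U_j$. We claim that
\[
B_{j,U_j}\le B_{j,U}\le C\,B_{j,U_j}\quad\text{on }U'\times\D,
\]
with $C$ independent of $\Phi$ and $\lambda$. The first inequality is clear. For the second, fix a cut-off function $\chi$ on $U$ equal to $1$ near $\overline{U'}$. Let $x\in U'$ be a smooth point, and let $f$ be holomorphic on $U\times\D$. Solve $\bar\partial g=f\bar\partial\chi$ with H\"ormander's estimate for the weight
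\[
\Phi+\lambda\phi_j+n\log|z-z(x)|^2+|z|^2+|\tau|^2 .
\]
The last three terms are uniformly bounded above, and uniformly bounded on the support of $\bar\partial\chi$. So $\chi f-g$ is holomorphic, with norm at most $C\|f\|$. The pole of the weight forces $g=0$ on $\{x\}\times\D$. The claim follows.

\emph{Step 2: comparison.} Cover $\overline{U'_j}\cap\overline{U'_l}$ by finitely many $U'\Subset U\subset U_j\cap U_l$ such that $\phi_j-\phi_l=2\operatorname{Re}g$ on $U$, with $g$ holomorphic. Multiplication by $e^{\lambda g}$ shows that $B_{j,U}e^{-\lambda\phi_j}=B_{l,U}e^{-\lambda\phi_l}$. By Step 1, $|\Phi_j-\Phi_l|\le C'$ on $(U_j'\cap U_l')\times\D$, with $C'$ independent of $\Phi$ and $\lambda$.

\emph{Step 3: lower bound.} At a smooth point $x$, choose $n$ of the coordinates $z$ such that $|\dd z_I|^2$ is comparable to $\omega^n$ at $x$. The Ohsawa--Takegoshi--Manivel theorem, applied to the bounded functions $z_I-z_I(x)$ and $\tau-\tau_0$, gives $f$ with $f(x,\tau_0)=1$ and
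\[
\|f\|^2\le C\,e^{-(\Phi+\lambda\phi_j)(x,\tau_0)}\,\frac{\mu}{\omega^n}(x).
\]
Hence $\Phi_j\ge\Phi+G-C$.

\emph{Step 4: gluing.} Write $B_{j,U_j}=\sum_l|f_l|^2$ for an orthonormal basis $(f_l)$. By Cartan's Theorem A, the $f_l$ generate $\cJ(\Phi)$. By Dini's theorem on the normalized blow-up, a finite partial sum is at least $\frac12B_{j,U_j}$ on $\overline{U_j'}\times\overline\D_{1/2}$. We replace $B_{j,U_j}$ by that sum and increase $C'$ by $1$.

Fix smooth functions $\chi_j\le0$ on $X$, equal to $0$ on $U_j''$ and to $-C'-3$ near $\partial U_j'$. Choose $C_0$ with $\ddc\chi_j\ge-C_0\omega$. Take the regularized maximum of the functions $\Phi_j+\chi_j$ over the indices with $x\in U'_j$. By Step 2, the $j$-th term does not contribute near $\partial U_j'$. The result is $(\lambda+C_0)\omega$-psh and has the required singularities. Averaging it over $S^1\times T$ changes it by $O(1)$ and yields $\Phi^\sharp$.
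\end{proof}

\subsection{The log canonical model}
We use the analytic version of the finite generation theorem of \cite{BCHM10}.

\begin{theorem}[\cite{Fuj22,DHP24}]\label{fg}
Let $\pi\colon Z\to Y$ be a projective morphism of complex spaces, and let $(Z,\Delta)$ be a klt pair with $\Delta$ an effective $\Q$-divisor. Then $\bigoplus_{k\ge0}\pi_*\cO_Z(\lfloor k(K_Z+\Delta)\rfloor)$ is a locally finitely generated $\cO_Y$-algebra.
\end{theorem}

\begin{prop}\label{lc}
Let $\ia$ be a flag ideal such that $\ia^c$ has a $\lambda_0$-potential. There are an integer $k\ge1$ and a flag ideal $\ib$, with normalized blow-up $\cX$, such that:
\begin{enumerate}[(i)]
\item $0\le c\ord_E\ia-\frac1k\ord_E\ib\le A(E)$ for every prime divisor $E$ over $W$;
\item the second inequality is an equality for every component $E$ of $\cX_0$;
\item $\ib^{1/k}$ has a $\lambda$-potential for every $\lambda>\lambda_0+C_0$.
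\end{enumerate}
\end{prop}
\begin{proof}
Put $e_E=c\ord_E\ia-A(E)$ and
\[
\ib_k=\{f\in\cO_W:\ \ord_Ef\ge ke_E\text{ for all }E\}.
\]
We only use integers $k$ such that $kc$ is an integer and $kK_X$ is Cartier. Let $\pi\colon\cZ\to W$ be any log resolution on which $\ia\cO_\cZ=\cO(-F)$ is invertible, and put
\[
L=-\sum_{E\subset\Gamma}e_EE=K_\cZ+\Gamma-\pi^*(K_W+X\times\{0\})-cF .
\]
Since $(\cZ,\Gamma)$ is log canonical, $e_E\le-\ord_EL$ for every $E$ over $W$. So the conditions for $E\subset\Gamma$ imply all the others. Only exceptional divisors have positive coefficients in $L$, and $W$ is normal. Therefore $\ib_k=\pi_*\cO(kL)$. This ideal is coherent and invariant, and it contains $\ia^{kc}$. It is thus a flag ideal, and it satisfies (i).

\emph{Step 1: finite generation.} Let $\Gamma'$ be the sum of the components of $\Gamma$ that are not in $\cZ_0$. They have positive coefficients in $L$. So for small rational $\varepsilon>0$, replacing $L$ by $L-\varepsilon\Gamma'$ does not change $\ib_k$ for sufficiently divisible $k$.

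Locally over $W$, the linear system of $-F$ is free. Take general members $H_1,\dots,H_N$ with $N>c$, and put
\[
\Delta=\Gamma-\varepsilon\Gamma'-\varepsilon\cZ_0+\frac cN\sum_iH_i .
\]
This divisor has simple normal crossing support and coefficients in $[0,1)$. Moreover $L-\varepsilon\Gamma'\sim_\Q K_\cZ+\Delta$ locally over $W$. By Theorem~\ref{fg} and compactness of $W$, there is $k$ such that $\ib_{k\ell}=\ib_k^\ell$ for all $\ell\ge1$. We set $\ib=\ib_k$.

\emph{Step 2: proof of (ii).} Write $\ib\cO_\cX=\cO(-B)$. Choose $\cZ$ with a morphism $\nu\colon\cZ\to\cX$. By (i), the divisor $P=kL+\nu^*B$ is effective. For $\ell\ge1$,
\[
\pi_*\cO(P-\ell\nu^*B)\subset\pi_*\cO(\ell P-\ell\nu^*B)=\ib_{k\ell}=\ib^\ell\subset\pi_*\cO(-\ell\nu^*B).
\]
Since $-B$ is ample over $W$, the sheaf $\nu_*\cO(P)\otimes\cO(-\ell B)$ is generated over $W$ for large $\ell$. The inclusions show that its sections lie in $\cO(-\ell B)$. Hence $\nu_*\cO(P)=\cO_\cX$. As $\cX$ is normal, $P$ is $\nu$-exceptional, which is (ii).

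\emph{Step 3: proof of (iii).} Let $\lambda_*<\infty$ be the infimum of the $\lambda$ for which $\ib^{1/k}$ has a $\lambda$-potential. Take $\lambda>\lambda_*$, a $\lambda$-potential $\Psi$ of $\ib^{1/k}$, and a $\lambda_0$-potential $\Phi$ of $\ia^c$. For small $\delta>0$, put
\[
\Xi=(k-1)\Psi+\Phi+(1-\delta)\log|\tau|^2 .
\]
Computing on $\cZ$, we have $f\in\cJ(\Xi)$ if and only if
\[
\ord_Ef>\tfrac{k-1}k\ord_E\ib+e_E-\delta b_E\qquad\text{for all }E\subset\Gamma .
\]
This condition is empty for $E\subset\Gamma'$. For $E\subset\cZ_0$ and $\delta$ small, it means $\ord_Ef\ge\frac{k-1}k\ord_E\ib+e_E$. The right side lies between $ke_E$ and $\ord_E\ib$. Therefore $\ib\subset\cJ(\Xi)\subset\ib_k=\ib$.

By Proposition~\ref{bergman}, $\ib$ has a $((k-1)\lambda+\lambda_0+C_0)$-potential. Letting $\lambda\to\lambda_*$, we get $k\lambda_*\le(k-1)\lambda_*+\lambda_0+C_0$. That is, $\lambda_*\le\lambda_0+C_0$.
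\end{proof}

\section{From geodesic rays to test configurations}\label{s4}

\subsection{The approximation theorem}
A psh geodesic ray from $0$ satisfies $u_t\le at$ for some integer $a$. Indeed, $\sup u_t\le C(1+d_1(0,u_t))$, and $u_t$ is convex in $t$.

\begin{theorem}[Theorem~\ref{D}]\label{approx}
In either setting, let $u_t\le at$ be a psh geodesic ray in $\cE^1$, starting at $0$, with $\fM'=\lim\fM(u_t)/t<\infty$. For each $\varepsilon>0$ there is a test configuration with $\fM^\NA\le\fM'+\varepsilon$ and $\liminf d_1(u_t,\psi_t)/t\le\varepsilon$. If $X$ is smooth, we may also arrange that $u_t-O(1)\le\psi_t\le at+O(1)$.
\end{theorem}
\begin{proof}
Subtracting $at$ from the ray, and adding $a\cX_0$ to $D$ at the end, we may assume $a=0$. The ray then defines an invariant $\omega$-psh function $U\le0$ on $X\times\D$. By convexity and Lemma~\ref{holder}, $\fH(u_t)\le Ct$ for $t\ge1$.

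Let $\beta$ be a large integer. Below, constants $C$ do not depend on $\beta$, whereas the terms $O(1)$ and $o(t)$ may.

\emph{Step 1: construction.} By (P1), $U$ has zero Lelong numbers over $\{\tau\ne0\}$ on a resolution of $X$. There $\mu$ has $L^{1+\varepsilon'}$ density for some $\varepsilon'>0$. By Skoda's theorem and H\"older's inequality, $\ia=\cJ(\beta^2U)$ is trivial on $\{\tau\ne0\}$.

Proposition~\ref{bergman} gives a $(\beta^2+C_0)$-potential of $\ia$, which we write as $\beta\Phi$. So $\Phi$ is a $(\beta+C_0)$-potential of $\ia^{1/\beta}$, and
\begin{equation}\label{Phi}
\Phi\ge\beta U+G/\beta-O(1).
\end{equation}
Fix an integer $C_1>2C_0$ and put $\lambda=\beta+C_1$. Apply Proposition~\ref{lc} with $c=1/\beta$. We obtain a strict $\lambda$-potential of $\ib^{1/k}$, which we write as $\lambda\psi$. It defines a test configuration $(\cX,D)$ with ray $(\psi_t)$.

Put $\eta=\fH^\NA(\cX,D)$, $\nu_t=\MA_v(u_t)$ and $\nu_t'=\MA_v(\psi_t)$. Proposition~\ref{lc}(i) gives $-O(1)\le\lambda\psi-\Phi\le\Theta+O(1)$ on a log resolution dominating the blow-ups of $\ia$ and $\ib$. Since $U,G\le0$ and $\lambda\ge\beta$, it follows from \eqref{Phi} that
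\begin{equation}\label{sandwich}
U+G/\beta^2-O(1)\le\psi\le O(1).
\end{equation}
This proves the last assertion of the theorem. By Proposition~\ref{lc}(ii) and Proposition~\ref{slope}(i),(ii),
\begin{equation}\label{key}
\int(\lambda\psi_t-\Phi_t)\,\nu_t'=\eta t+o(t),\qquad\log\int e^{\lambda\psi_t-\Phi_t}\dd\mu\le o(t).
\end{equation}

\emph{Step 2: two entropy estimates.} By the definition of $\ia$, the function $e^{\beta\Phi-\beta^2U}$ is integrable near $X\times\{0\}$. In polar coordinates, this says that $e^{-t}\int e^{\beta\Phi_t-\beta^2u_t}\dd\mu$ is integrable in $t$ at infinity. Hence
\[
\int e^{\beta(\Phi_t-\beta u_t)}\dd\mu\le e^t
\]
for an unbounded set of times. From now on $t$ belongs to this set.

Apply \eqref{jensen} to $\nu_t$ with the two functions $\lambda\psi_t-\Phi_t$ and $\beta(\Phi_t-\beta u_t)$. Dividing the second inequality by $\beta$ and adding, we get
\begin{equation}\label{upper}
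\int(\lambda\psi_t-\beta u_t)\,\nu_t\le\fH(u_t)+Ct/\beta+o(t).
\end{equation}
By \eqref{Gbound} and Proposition~\ref{slope}(iii),
\begin{equation}\label{GG}
\int|G|\,\nu_t\le Ct,\qquad\int|G|\,\nu_t'\le C\eta t+o(t).
\end{equation}
Combining \eqref{Phi}, \eqref{key} and \eqref{GG} gives
\begin{equation}\label{lower}
\int(\lambda\psi_t-\beta u_t)\,\nu_t'\ge(1-C/\beta)\,\eta t+o(t).
\end{equation}

\emph{Step 3: the distance.} We have $\lambda\psi_t-\beta u_t=\lambda(\psi_t-u_t)+C_1u_t$, and $\int|u_t|\nu_t\le Ct$ by (P1). So \eqref{mono} and \eqref{upper} give
\begin{equation}\label{small}
\int(\psi_t-u_t)\,\nu_t'\le\int(\psi_t-u_t)\,\nu_t\le Ct/\beta+o(t).
\end{equation}
We can also write
\begin{equation}\label{split}
\lambda\psi_t-\beta u_t=\beta(\psi_t-u_t)+C_1\psi_t .
\end{equation}
Since $\psi_t\le O(1)$, the left side of \eqref{lower} is at most $Ct+o(t)$. Hence $\eta\le C$ for all large $\beta$.

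By \eqref{sandwich}, $|\psi_t-u_t|\le\psi_t-u_t+2|G|/\beta^2+O(1)$. Integrating against $\nu_t+\nu_t'$ and using (P1), \eqref{GG} and \eqref{small}, we obtain
\begin{equation}\label{dist}
d_1(u_t,\psi_t)\le Ct/\beta+o(t).
\end{equation}

\emph{Step 4: the slope.} Subtract \eqref{upper} from \eqref{lower} and use \eqref{split}. The term $\beta\int(\psi_t-u_t)(\nu_t'-\nu_t)$ is non-positive by \eqref{mono}, and $\eta\le C$. This leaves
\[
\eta t\le\fH(u_t)+C_1\int\psi_t\,(\nu_t'-\nu_t)+Ct/\beta+o(t).
\]
By \eqref{dist}, we may apply \eqref{hold} with $r=Ct$ for $t$ large. It bounds both the last integral and $|\fR(\psi_t)-\fR(u_t)|$ by $C\beta^{-\gamma}t+o(t)$. Therefore
\[
\eta t+\fR(\psi_t)\le\fM(u_t)+C(\beta^{-\gamma}+\beta^{-1})\,t+o(t).
\]
Dividing by $t$ gives $\fM^\NA\le\fM'+C(\beta^{-\gamma}+\beta^{-1})$. Together with \eqref{dist}, this proves the theorem for $\beta$ large.
\end{proof}

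\section{The Yau--Tian--Donaldson conjecture}\label{s5}

\subsection{Stability and coercivity}
The following theorem contains Theorem~\ref{B}.

\begin{theorem}\label{coercive}
In either setting, the following are equivalent:
\begin{enumerate}[(i)]
\item $\fM$ is coercive modulo $T_\C$ on $\cE^1$;
\item $\fM$ is coercive modulo $T_\C$ on $\cH$;
\item $(X,\alpha)$ is $T$-uniformly K-stable.
\end{enumerate}
They imply that $\Fut=0$.
\end{theorem}
\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by Proposition~\ref{slope}. Assume (iii).

The ray $e^{t\xi}\cdot0$ has Mabuchi slope $\Fut(e^\xi)$. Since $\fM^\NA\ge0$ on all test configurations, Theorem~\ref{approx} shows that $\Fut(e^\xi)\ge0$. Replacing $\xi$ by $-\xi$ gives $\Fut=0$.

Suppose that (i) fails. Then there are $u^j\in\cE^1$ with $\fM(u^j)\le|u^j|_T/j-j$. Since $\fM$ is invariant under $T_\C$ and translations, we may assume that $L_j=d_1(0,u^j)\le|u^j|_T+1$. The bound $\fM\ge-C(1+d_1(0,\cdot))$ forces $L_j\to\infty$. The unit speed geodesic from $0$ to $u^j$ satisfies
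\[
|u^j_t|_T\ge|u^j|_T-(L_j-t)\ge t-1 .
\]
Lemma~\ref{rays} yields a ray with $\fM(u_t)\le\fM(0)$ and $|u_t|_T\ge t-1$.

Apply Theorem~\ref{approx} to this ray. The resulting test configuration has $\fM^\NA\le\varepsilon$, and $|\psi_t|_T\ge(1-2\varepsilon)t$ along a sequence $t\to\infty$. By Proposition~\ref{slope}(iv), $\fJ_T^\NA\ge(1-2\varepsilon)/C$, with $C$ independent of $\varepsilon$. For small $\varepsilon$ this contradicts (iii).
\end{proof}

\subsection{Main theorem}
Let $X$ be smooth, and let $T$ be a maximal compact torus in its reduced automorphism group. Let $v,w_0>0$ be smooth weights. There is a unique affine function $\ell$ such that, for $w=w_0\ell$, the functional $\fM$ is invariant under $T_\C$ and translations. Its critical points are the \emph{$(v,w_0)$-extremal metrics} \cite{Lah19}. For $v=w_0=1$ they are Calabi's extremal metrics.

We use the following analytic theorem: \emph{$\alpha$ contains a $T$-invariant $(v,w_0)$-extremal metric if and only if $\fM$ is coercive modulo $T_\C$ on $\cH$.} Necessity is \cite[Theorem 1.1]{AJL23}. Sufficiency is due to \cite{CC21b} for cscK metrics, to \cite{He19} for extremal metrics, and to \cite{DJL,HL} for log-concave $v$. Log-concavity was removed in \cite[\S2]{JP26}.

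\begin{theorem}[Theorem~\ref{A}]
The class $\alpha$ contains a $T$-invariant $(v,w_0)$-extremal metric if and only if $(X,\alpha)$ is $T$-uniformly K-stable for the weights $(v,w_0\ell)$. It contains a cscK metric if and only if $(X,\alpha)$ is $T$-uniformly K-stable for the weights $(1,\us)$.
\end{theorem}
\begin{proof}
The first assertion follows from the analytic theorem and Theorem~\ref{coercive}. For the second, take $v=w_0=1$. Stability for $(1,\us)$ implies $\Fut=0$, that is, $\ell=\us$. The existence of a cscK metric also implies $\ell=\us$. By Calabi's theorem, any extremal metric becomes $T$-invariant after applying an automorphism. So the second assertion follows from the first.
\end{proof}

\section{The infimum of the Calabi functionals}\label{s6}
In this section $X$ is smooth, $T$ is trivial, $v=1$ and $w=\us$; thus $\fM(0)=0$. We fix $1\le p<\infty$ and the conjugate exponent $q$. We write $S(u)=\Scal(\omega_u)$, $\tr_u=\tr_{\omega_u}$ and $\Delta_u=\tr_u\ddc$. For a test configuration we put
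\[
\|(\cX,D)\|_p=\min_{c\in\R}\|h-c\|_{L^p(\cX_0)},
\]
using the probability measure $\Omega^n/V$ on the cycle $\cX_0$. For $p=2$ this is the usual $L^2$ norm.

\subsection{Velocities of geodesics}
For $u\in\cH$, let $(u_s)_{0\le s\le1}$ be the psh geodesic from $0$ to $u$. Let $g_0(u)$ and $g_1(u)$ be its initial and final velocities. They are continuous \cite{Che00} and take values in $[\inf u,\sup u]$. The law of $g_0(u)$ under $\MA(0)$ equals the law of $g_1(u)$ under $\MA(u)$, and has mean $\fE(u)$ \cite{Ber18}. The $L^p$ norm of $g_i(u)-c$ is the distance $d_p(c,u)$ \cite{Dar15}. Put
\[
N(u)=\min_c\|g_1(u)-c\|_{L^p(\MA(u))}=\min_cd_p(c,u).
\]
Since $d_1\le d_p$, both $|\fR(u)|$ and $\sup u-\fE(u)$ are at most $C(1+N(u))$.

For a closed $(1,1)$-form $\chi$, put $\bar\chi=n[\chi]\cdot\alpha^{n-1}/V$. Let $\fR_\chi$ be the primitive of $(\tr_u\chi-\bar\chi)\MA(u)$ that vanishes at $0$. Thus $\fM=\fH-\fR_\rho$, and $\fR_\omega=\mathrm I-\fJ\ge0$. If $\chi\ge0$ and $g$ is the initial velocity of the geodesic from $u\in\cH$ to $u'\in\cH$, then \cite[\S3]{BB17}
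\begin{equation}\label{subslope}
(\fM+\fR_\chi)(u')\ge(\fM+\fR_\chi)(u)+\int g\,\big(\us-S(u)+\tr_u\chi-\bar\chi\big)\MA(u).
\end{equation}

\begin{lemma}\label{vel}
\begin{enumerate}[(i)]
\item The map $g_0$ extends to an order-preserving map $\cE^1\to L^1(\mu)$, commuting with translations, such that $\|g_0(u)-g_0(u')\|_{L^1}\le d_1(u,u')$. Along a geodesic from $0$, we have $g_0(u_t)=t\,g_0(u_1)$.
\item On each set $\{u\in\cH:\|u\|_{C^2}\le C,\ \omega_u\ge\omega/C\}$, the map $g_1$ is Lipschitz from $C^2$ to $C^0$.
\item For a test configuration and $c\in\R$, we have $d_p(ct,\psi_t)/t\to\|h-c\|_{L^p(\cX_0)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $g_0(u)=\inf_su_s/s$. This commutes with decreasing limits. Hence $\int g_0(u)\dd\mu=\fE(u)$ on $\cE^1$, and the algebraic properties follow from the smooth case. Let $P$ be the largest $\omega$-psh function below $u$ and $u'$. Then $g_0(P)\le\min(g_0(u),g_0(u'))$, so
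\[
\|g_0(u)-g_0(u')\|_{L^1}\le\fE(u)+\fE(u')-2\fE(P)=d_1(u,u').
\]

(ii) It suffices to treat nearby $u,u'$. Write $u'=(1-\theta)u+\theta u''$, with $\theta=C'\|u-u'\|_{C^2}<1$. For $C'$ large, $u''$ is $\omega$-psh and $|u''|\le C''$. The path
\[
(1-\theta)u_s+\theta\max\{-2C''s,\ u''-2C''(1-s)\}
\]
is a subgeodesic from $0$ to $u'$, so it lies below $u'_s$. Comparing velocities at $s=1$ gives $g_1(u')\le(1-\theta)g_1(u)+2C''\theta$. The claim follows by symmetry.

(iii) This is known \cite{His16b,Der18}; here is a short proof. The geodesic on $[0,t]$ from $0$ to $\psi_t$ lies above $\psi_s-C(1-s/t)$. Hence $g_1(\psi_t)/t\le h_t+C/t$. Both sides are uniformly bounded, and their means under $\MA(\psi_t)$ have the same limit, namely the slope of $\fE(\psi_t)$. So their difference tends to $0$ in $L^p(\MA(\psi_t))$. It remains to use the convergence of $\MA(\psi_t)$ to $\Omega^n/V$ on $\cX_0$.
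\end{proof}

\subsection{Metrics with small Calabi energy}
We use the following estimate of Chen--Cheng \cite{CC21a,CC21b}. Suppose that $u\in\cH$ and $f=\log(\omega_u^n/\omega^n)$ satisfy $\Delta_uf=\tr_u\zeta-\tilde F$, where $\zeta$ is a smooth closed $(1,1)$-form and $\tilde F$ is a smooth function. Then, for every $r<\infty$,
\begin{equation}\label{CC}
\|u-\sup u\|_{W^{4,r}}\le C,\qquad \omega/C\le\omega_u\le C\omega,
\end{equation}
where $C$ depends only on $(X,\omega)$, $r$, $\zeta$ and bounds for $\fH(u)$ and $\|\tilde F\|_\infty$. The constant is uniform when $\zeta$ ranges over a compact family.

\begin{prop}\label{small-calabi}
Let $\kappa\ge0$. If $\fM+\kappa N$ is bounded below on $\cH$, then $\inf_{u\in\cH}\|S(u)-\us\|_{L^q}\le\kappa$.
\end{prop}
\begin{proof}
Fix $\varepsilon\in(0,1)$ and put $\kappa'=\kappa+2\varepsilon$. We write $g_1$ and $N$ for $g_1(u)$ and $N(u)$.

\emph{Step 1: the equation.} Define
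\[
F_0(u)=\begin{cases}\kappa'(1+N^p)^{-1/q}\,|g_1-c|^{p-2}(g_1-c)&\text{if }p>1,\\ \kappa'\tanh(g_1-c)&\text{if }p=1,\end{cases}
\]
where $c$ is the unique constant for which $\int F_0(u)\MA(u)=0$. If $p>1$, then $\|g_1-c\|_{L^p}=N$. In both cases $\|F_0\|_{L^q}\le\kappa'$ and $\int F_0\,g_1\MA(u)\ge\kappa'(N-1)$.

Call a smooth function $F$ \emph{admissible for $u$} if $\int F\MA(u)=0$ and $\|F-F_0(u)\|_\infty\le\varepsilon$. Such a function satisfies
\begin{equation}\label{adm}
\|F\|_{L^q}\le\kappa+3\varepsilon,\qquad\int Fg_1\MA(u)\ge(\kappa+\varepsilon)N-\kappa'.
\end{equation}
Fix $K>0$ such that $\chi=\rho+K\omega>0$. For $\sigma\in(0,1]$, consider the equation
\begin{equation}\label{path}
S(u)-\us=(1-\sigma)(\tr_u\chi-\bar\chi)+\sigma F,\qquad F\text{ admissible for }u\in\cH .
\end{equation}
By \eqref{adm}, it is enough to solve it for $\sigma=1$. We first bound all its solutions, with constants independent of $\sigma$ and $F$.

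\emph{Step 2: the entropy.} We have
\[
\fM+(1-\sigma)\fR_\chi=\sigma\fM+(1-\sigma)(\fH+K\fR_\omega)\ge\sigma\fM .
\]
Apply \eqref{subslope} to the form $(1-\sigma)\chi$, with $u'=0$ and $g=-g_1$. After dividing by $\sigma$, it gives $\fM(u)+\int Fg_1\MA(u)\le0$. By \eqref{adm} and the hypothesis, $\varepsilon N\le C$. Hence $\fH(u)=\fM(u)-\fR(u)\le C$.

If $p>1$, then $g_1-c\le\sup u-\fE(u)+|\fE(u)-c|\le C(1+N)$. So in both cases $F\le C$.

\emph{Step 3: the uniform estimate.} We adapt the argument of \cite{CC21a,DD} so that it needs only this upper bound on $F$. Normalize $\sup u=0$ and put $f=\log(\omega_u^n/\omega^n)$. Since $S(u)=\tr_u\rho-\Delta_uf$, equation \eqref{path} gives $\Delta_uf\ge-C-C_2\tr_u\omega$.

By Yau's theorem there are $\phi,\phi'\in\cH$, with supremum $0$, such that
\[
\omega_\phi^n=b^{-1}\sqrt{1+f^2}\,\omega_u^n,\qquad\omega_{\phi'}^n=b'^{-1}(1-u)\,\omega^n .
\]
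Here $1\le b\le C$ by the entropy bound. As $u$ is bounded in $L^2$, we have $1\le b'\le C$, and Ko{\l}odziej's estimate gives $|\phi'|\le C$.

Fix $\delta\in(0,1]$ such that $\int e^{-2\delta\varphi}\dd\mu\le C$ for all $\varphi\in\cH$ with supremum $0$. The function $Q=f+\delta\phi+\phi'-(C_2+2)u$ satisfies
\[
\Delta_uQ\ge-C+\delta\tr_u\omega_\phi+\tr_u\omega_{\phi'} .
\]
At a maximum point of $Q$, both traces are bounded. By the arithmetic--geometric mean inequality, so are $\sqrt{1+f^2}$ and $(1-u)e^{-f}$. Thus $f$ and $u$ are bounded at that point, and $Q\le C$ everywhere.

It follows that $f\le C-\delta\phi$, so $e^f$ is bounded in $L^2$. Ko{\l}odziej's estimate now bounds $u$. Since $g_1$ and $c$ lie in $[\inf u,\sup u]$, we get $|F|\le C$. Therefore \eqref{CC} applies. It bounds $f$, the $C^{3,1/2}$ norm of $u-\sup u$, and $\omega_u$ from below.

\emph{Step 4: the degree argument.} For a large constant $C_*$, let
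\[
\mathcal U=\{u\in C^{3,1/2}(X):\ \|u\|_{C^{3,1/2}}<C_*,\ \omega_u>\omega/C_*\}.
\]
Its closure $\overline{\mathcal U}$ is compact in $C^2$. By Lemma~\ref{vel}(ii), $g_1$ and hence $F_0$ extend to maps $\overline{\mathcal U}\to C^0(X)$ that are continuous for the $C^2$ topology. So the heat operator $\Pi$ of $\omega$ at a small time satisfies $\|\Pi F_0-F_0\|_\infty\le\varepsilon/2$ on $\overline{\mathcal U}$. Put $F(u)=\Pi F_0(u)-\int\Pi F_0(u)\MA(u)$. This function is admissible for $u$.

For $u\in\overline{\mathcal U}$ and $\sigma\in[0,1]$, solve in turn
\[
\Delta_u\hat f=\sigma\big(\tr_u\chi-\bar\chi-F(u)\big),\quad\int\hat f\,\dd\mu=0,\qquad\text{and}\qquad\omega_{u'}^n=e^{\hat f+Ku'}\omega^n .
\]
Put $\mathcal T_\sigma(u)=u'$. Schauder's estimates bound $\hat f$ in $C^{3,1/2}$, and the Aubin--Yau estimates then bound $u'$ in $C^{4,1/2}$. With uniqueness of the solutions, this shows that $\mathcal T$ is a continuous compact homotopy. Moreover $\mathcal T_0\equiv0$.

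A fixed point with $\sigma>0$ is smooth by elliptic regularity, and it satisfies $f=\hat f+Ku$. Taking $\Delta_u$ and using $\bar\chi=\us+Kn$, we see that it solves \eqref{path}. Also $K\int u\,\dd\mu=\int f\,\dd\mu$, so the bounds of Step 3 control $u$ itself. These bounds do not depend on $C_*$ or $\Pi$. For $C_*$ large, there is thus no fixed point on $\partial\mathcal U$. The Leray--Schauder degree of $\mathrm{id}-\mathcal T_1$ is then $1$, and \eqref{path} has a solution with $\sigma=1$.
\end{proof}

\subsection{The sharp lower bound}
\begin{proof}[Proof of Theorem~\ref{C}]
By Remark~\ref{DF}, we may work with $\fM^\NA$. Let $\kappa_0$ be the infimum in the statement. For $u\in\cH$, a test configuration and $c\in\R$, inequality \eqref{subslope} and H\"older's inequality give
\[
\fM(\psi_t)=\fM(\psi_t-ct)\ge\fM(u)-\|S(u)-\us\|_{L^q}\,d_p(u,\psi_t-ct).
\]
By Proposition~\ref{slope} and Lemma~\ref{vel}(iii), it follows that
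\begin{equation}\label{easy}
\fM^\NA(\cX,D)\ge-\kappa_0\|(\cX,D)\|_p .
\end{equation}
This proves one inequality, and the whole theorem if $\kappa_0=0$.

Let $0<\kappa<\kappa_0$. By Proposition~\ref{small-calabi}, there are $u^j\in\cH$ with $\fM(u^j)\le-\kappa N(u^j)-j$. After a translation, $L_j=d_p(0,u^j)$ equals $N(u^j)$. It tends to infinity because $\fM\ge-C(1+N)$.

Apply Lemma~\ref{rays} to the geodesics from $0$ to $u^j$ of unit $d_p$-speed. We get a ray with $\fM(u_t)\le-\kappa t$. By Lemma~\ref{vel}(i) and Fatou's lemma, $g=g_0(u_1)$ satisfies $\|g\|_{L^p}\le1$.

Theorem~\ref{approx} gives a test configuration with $\fM^\NA\le-\kappa+\varepsilon$. By Lemma~\ref{vel}(i), along a sequence $t\to\infty$ the functions $g^t=g_0(\psi_t)/t$ satisfy
\[
\|g^t-g\|_{L^1}\le2\varepsilon,\qquad g-1\le g^t\le a+1,
\]
where $a$ does not depend on $\varepsilon$. By dominated convergence, these conditions imply $\|g^t\|_{L^p}\le1+\theta(\varepsilon)$, with $\theta(\varepsilon)\to0$ as $\varepsilon\to0$. Lemma~\ref{vel}(iii) then gives $\|(\cX,D)\|_p\le1+\theta(\varepsilon)$. For $\varepsilon<\kappa$, this norm is positive by \eqref{easy}, and
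\[
\frac{-\fM^\NA(\cX,D)}{\|(\cX,D)\|_p}\ge\frac{\kappa-\varepsilon}{1+\theta(\varepsilon)} .
\]
Letting $\varepsilon\to0$ and $\kappa\to\kappa_0$ proves the formula. The statement on K-semistability follows from the case $q=\infty$ and \eqref{easy}.
\end{proof}

\end{document}
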